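\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Var}{Var}

\title{On the homotopy type of a typical simplicial complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\K$ be chosen uniformly from all simplicial complexes on $n$ labeled vertices. We show that for odd $n$, with probability tending to 1, $\K$ is homotopy equivalent to a wedge of spheres, and we find asymptotically the number of spheres of each dimension.

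The main step is to show that the homological phase transition of the Linial--Meshulam complex in the middle dimension has width smaller than every negative power of $n$. This also shows that for even $n$ the total Betti number of $\K$ is smaller than in the odd case by a superpolynomial factor.
\end{abstract}

\section{Introduction}

A striking number of the complexes that arise in combinatorics turn out to be wedges of spheres, and one aim of the theory of random complexes has been to decide whether this is what should be expected (see the survey \cite{Kahle}). Nearly all of that theory concerns complexes of small dimension, which are a vanishing fraction of the whole. Here we consider the uniform measure.

A \emph{complex on} $[n]=\{1,\ldots,n\}$ is a family of subsets of $[n]$ closed under taking subsets. Let $\K$ be a uniformly random one. A statement holds \emph{almost surely} (a.s.) if its probability tends to 1 as $n\to\infty$. Homology is reduced throughout, and $\beta_i$ is the $i$th Betti number. The topology of $\K$ was taken up by Markstr\"om and Pinto \cite{MP}, and the basic question is the following.

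\begin{question}\label{Q}
What are the homology and the homotopy type of $\K$ likely to be?
\end{question}

Using Korshunov's solution of Dedekind's problem \cite{Kor}, Markstr\"om and Pinto confine the homology to a few middle degrees and estimate the Euler characteristic. They also obtain lower bounds of about $2^{n/2}$ on Betti numbers by counting boundaries of simplices, and conjecture that for even $n$ their bound is tight. As far as we know, there has been no nontrivial upper bound on the middle Betti numbers and no result about torsion. We answer Question~\ref{Q} for odd $n$.

\begin{thm}\label{MT}
{\rm (a)} If $n=2k+1$, then $\K$ is a.s. homotopy equivalent to a wedge of
\[
(1+o(1))\frac{2^n}{\sqrt{2\pi n^3}}\ \text{ spheres of dimension } k-1
\]
and
\[
(1+o(1))\frac{2^{n/2}}{2\sqrt{\pi n}}\ \text{ spheres of one other dimension.}
\]
The other dimension is $k-2$ or $k$, each with probability $1/2+o(1)$.

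{\rm (b)} If $n$ is even, then over any given field the Betti numbers of $\K$ a.s. have sum at most $2^n\exp(-n^{1/61})$.
\end{thm}

Korshunov's theorem says that $\K$ is a small perturbation of $Y_{1/2}(n,k)$ for some $k\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$. Here $Y_p(n,k)$ is the \emph{Linial--Meshulam complex}, which contains all sets of size less than $k$ and each $k$-set independently with probability $p$.

For fixed $k$ this complex is well understood. The threshold for vanishing of $H_{k-2}$ was found in \cite{LM,MW} for finite coefficients and in \cite{HKP,LuP,NP} for integer coefficients. The threshold for the appearance of large real cycles was found in \cite{AL,LP}. For our $k$, the natural guess is that the latter threshold is $p=k/n$, where the expected number of $k$-sets equals the rank of the full boundary map. This is true in a strong sense.

\begin{thm}\label{LMT}
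Let $k\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$ and fix $a>0$. If $|p-k/n|\geq n^{-a}$, then $Y_p(n,k)$ is a.s. homotopy equivalent to a wedge of spheres. If $p\geq k/n+n^{-a}$, then a.s. $\beta_{k-2}$ is within $2^{o(n)}$ of the number of $(k-1)$-sets that lie in no $k$-set of the complex.
\end{thm}

For odd $n$ the complex $\K$ is at distance only $1/(2n)$ from the critical point, which is why such precision is needed. For even $n$ it sits exactly at the critical point, and there Question~\ref{Q} remains open. We expect a wedge of $2^{n/2+o(n)}$ spheres, though in fixed dimension experiments find enormous torsion for a short time near the transition \cite{KLNP}. The exponent $1/61$ has not been optimized.

\medskip
There is a parallel problem in coding theory. The coboundaries of a simplex form a linear code, and to locate the transition at $k/n$ is to say that this code achieves capacity on the erasure channel. For Reed--Muller codes the corresponding fact was proved in \cite{KKMPSU} from sharp threshold theorems for symmetric Boolean functions. Those theorems would give a window of inverse polylogarithmic width in $n$ here, which is far too wide. A nearly optimal window for Reed--Muller codes has recently been announced \cite{RM}; we do not use that result.

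\section{Proof}

\emph{Notation.}
Let $k\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$, $b=n-k$, $\kappa=k/n$ and $N=\binom nk$. We call $k$-sets \emph{cells} and $(k-1)$-sets \emph{ridges}, and write $E$ for the set of cells. Adjacency, distance and connectivity refer to Johnson graphs, in which two sets of equal size are adjacent if their symmetric difference has size 2. The \emph{star} of a ridge is the set of cells containing it, and $\st A$ is the union of the stars of the members of $A$. We identify $Y\subseteq E$ with the complex obtained by adding all smaller sets, put $\bar Y=E\sm Y$, and write $Y_p$ for $Y_p(n,k)$. A ridge is \emph{isolated} if its star misses $Y$.

Given a field $\F$, let $d$ be the coboundary operator of the full simplex and let $\Z\subseteq\F^E$ be the space of coboundaries, or equivalently of cocycles. For any vertex $v$, the values of $\alpha\in\Z$ on the cells containing $v$ may be prescribed arbitrarily, and
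\begin{equation}\label{cone}
\alpha=d\omega,\quad\text{where $\omega(\rho)=\pm\alpha(\rho+v)$ if $v\notin\rho$, and $\omega(\rho)=0$ otherwise.}
\end{equation}
Thus $\dim\Z=\kappa N$. Let $\Z(T)$ consist of the members of $\Z$ supported in $T$, and let $z(T)=\dim\Z(T)$. Then
\begin{equation}\label{betti}
\beta_{k-2}(Y)=z(\bar Y),\qquad \beta_{k-1}(Y)=z(\bar Y)+|Y|-\kappa N .
\end{equation}

We write $\av u$ for the average of $u\in\mathbb R^E$, and $\av{u,w}=\av{uw}$. A \emph{profile} is a vector $\pp\in[0,1]^E$; it defines a random $Y$ containing each $\sigma$ independently with probability $p_\sigma$. A cell $\sigma$ is \emph{free} if some member of $\Z$ is nonzero at $\sigma$ and zero on $Y\sm\{\sigma\}$. Put
\[
h(\pp)=\E\, z(\bar Y)/N,\qquad q_\sigma(\pp)=\Pr(\sigma\text{ is free}),\qquad \bar q=\av q .
\]
Then $\partial h/\partial p_\sigma=-q_\sigma/N$ and $q$ is decreasing in $\pp$. So for $\pp'\leq\pp$,
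\begin{equation}\label{slope}
\av{\pp-\pp',q(\pp)}\leq h(\pp')-h(\pp)\leq\av{\pp-\pp',q(\pp')}.
\end{equation}
These definitions and \eqref{slope} make sense for any subspace of $\F^E$ in place of $\Z$, and $q$ is increasing in the subspace.

By \emph{duality} we mean passage from $Y$ to the family $\{[n]\sm\sigma:\sigma\in\bar Y\}$ of $b$-sets. Complementation, with suitable signs, takes cycles to cocycles. Hence duality exchanges the two Betti numbers in \eqref{betti}, exchanges free and nonfree cells, and replaces $(\kappa,\pp,q,h)$ by $(1-\kappa,\,1-\pp,\,1-q,\,h+\av\pp-\kappa)$.

\medskip
Most of our work goes into the following estimate, in which
\[
\eps=\exp(-n^{1/60}).
\]

\begin{lemma}\label{ML}
Uniformly in $\F$, the constant profile $\kappa$ satisfies $h(\kappa)=O(\eps)$.
\end{lemma}

A union bound converts this into an exact statement over the integers.

\begin{prop}\label{P}
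Fix a positive integer $a$ and let $p=\kappa+n^{-a}$. Let $A$ be a random set of ridges, independent of $Y_p$, with
\begin{equation}\label{A}
\Pr(A\supseteq A_0)\leq 2^{-b|A_0|}\quad\text{for all }A_0 .
\end{equation}
Then a.s., for every $Y\supseteq Y_p\sm\st A$, the group $H_{k-2}(Y;\mathbb Z)$ is free and its rank is within $2^{o(n)}$ of the number of isolated ridges of $Y$.
\end{prop}

We first derive the theorems, then prove the proposition, and finally prove the lemma. Recall that a finite simply connected complex whose integer homology is free and lies in two consecutive degrees is homotopy equivalent to a wedge of spheres \cite[Example 4C.2]{Hat}.

\medskip\noindent
\emph{Proof of Theorem~\ref{LMT}.}
For $p>\kappa$, use Proposition~\ref{P} with $A=\emptyset$. For $p<\kappa$, duality shows that a.s. the Betti numbers do not depend on $\F$, so again there is no torsion. \qed

\medskip
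Let $\mathcal M_k$ be the set of complexes on $[n]$ with the following two properties.
\begin{itemize}
\item All sets of size at most $k-2$ are present, and none of size at least $k+2$.
\item The family $A$ of missing ridges and the family $B$ of present $(k+1)$-sets each have size at most $2^{n/2}$, and their components have size at most 2.
\end{itemize}
The next statement is Korshunov's theorem \cite{Kor}, applied to $\K$ and to its Alexander dual $\{[n]\sm S:S\notin\K\}$, which is also uniform. See \cite[Sections 1.1, 3 and 5]{MP}.

\begin{thm}\label{Kor}
A.s. $\K\in\mathcal M_{\lfloor n/2\rfloor}\cup\mathcal M_{\lceil n/2\rceil}$.
\end{thm}

\noindent
\emph{Proof of Theorem~\ref{MT}.}
Let $k=\lfloor n/2\rfloor$ and condition on $\K\in\mathcal M_k$. The set $Y$ of cells of $\K$ can be generated from a copy of $Y_{1/2}$, independent of $(A,B)$, by deleting $\st A$ and adding the cells contained in members of $B$. Thus $\K$ differs from $Y_{1/2}$ in $O(n2^{n/2})$ faces. Part (b) follows from Lemma~\ref{ML}, \eqref{betti} and Markov's inequality.

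Now let $n=2k+1$, so that $1/2-\kappa=1/(2n)$. The probability of a pair $(A,B)$ is proportional to $2^m$, where $m$ is the number of cells it leaves unconstrained. Removing $A_0$ from $A$ increases $m$ by at least $b|A_0|$, and this gives \eqref{A}. So Proposition~\ref{P}, with $a=2$, applies to $Y$.

Each member of $B$ contains a cell lying in no other member. Hence $\K\cup A$ collapses to a $(k-1)$-dimensional complex containing all ridges. Its homology therefore lies in degrees $k-2$ and $k-1$, and is a.s. free, since $H_{k-2}(\K\cup A)=H_{k-2}(Y)$. Each $\rho\in A$ lies in a cell whose other ridges are in $\K$, so its boundary is null-homotopic in $\K$. Thus $\K\cup A$ is homotopy equivalent to the wedge of $\K$ with $|A|$ spheres of dimension $k-2$. It follows that $\K$, which is simply connected, is a.s. a wedge of spheres of dimensions $k-2$ and $k-1$.

Moreover, $\beta_{k-2}(\K)$ is within $2^{o(n)}$ of the number $X$ of isolated ridges outside $A$. By \eqref{A}, a.s. no ridge has three neighbors in $A$. Given such a pair $(A,B)$, all but $O(n^22^{n/2})$ ridges have unconstrained stars, and a ridge outside $A$ has at most two cells of its star in $\st A$. So $X$ has conditional mean
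\[
(1+o(1))\tbinom n{k-1}2^{-b-1}=(1+o(1))\,2^{n/2}/(2\sqrt{\pi n}).
\]
Only stars of adjacent ridges meet, and they share one cell, so the variance of $X$ is at most a constant times its mean. This gives $\beta_{k-2}(\K)$. The Euler characteristic then gives, a.s.,
\[
\beta_{k-1}(\K)=N/2-\kappa N+O(n2^{n/2})=(1+o(1))N/(2n).
\]

Finally, Alexander duality is a bijection from $\mathcal M_k$ to $\mathcal M_{k+1}$, and it identifies $H_i$ of a complex with $H^{n-3-i}$ of its dual. It sends degrees $k-1$ and $k-2$ to $k-1$ and $k$. \qed

\medskip\noindent
\emph{Proof of Proposition~\ref{P}.}
A \emph{bond} is a minimal nonempty support of a member of $\Z$ over $\F_\ell$, for some prime $\ell$. By the equation $d\alpha=0$, a bond is connected, and no $(k+1)$-set contains exactly one of its cells. We show that a bond missing $Y^-:=Y_p\sm\st A$ is either local or grows quickly, and then exclude the second kind.

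Set $r=12a+38$ and $j=3(2r+a+3)$. A ridge $\rho$ is \emph{near} a cell $\sigma$ if $|\rho\triangle\sigma|\leq 3j$. A \emph{fan} is a nonempty set of at most $j$ ridges lying in a common cell. A vertex $v$ \emph{completes} a fan if $\rho+v\in Y_p$ for each of its ridges $\rho$, and the fan is \emph{poor} if fewer than $\sqrt n$ vertices complete it. A ridge $\rho$ is \emph{weak} if $\rho\in A$ or $\{\rho\}$ is poor.

Given boundedly many disjoint fans, the cells $\rho+v$ become distinct once we discard $O(1)$ vertices $v$. So the fans $\Phi$ are all poor with probability at most $\prod_\Phi(1-p^{|\Phi|})^{(1-o(1))b}$. Together with \eqref{A}, this shows that $t\leq3$ given ridges are all weak with probability at most $2^{-tn/2+o(n)}$. There are fewer than $2^n$ cells, each near $n^{O(1)}$ ridges, so a.s.:
\begin{enumerate}
\item[(i)] no three weak ridges are near a common cell, and there are at most $2^{o(n)}$ adjacent pairs of weak ridges;
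\item[(ii)] for each $\sigma$, some set of $O(1)$ ridges near $\sigma$ meets every poor fan whose ridges are near $\sigma$.
\end{enumerate}
For (ii), take the union of a maximal disjoint family of such fans.

Assume (i) and (ii), and let $C$ be a bond missing $Y^-$. Suppose $\sigma_0\in C$ contains no weak ridge. We claim that
\begin{equation}\label{grow}
\text{for $i\leq j$, at least $n^{i/3}$ cells of $C$ are at distance $i$ from $\sigma_0$.}
\end{equation}
Mark the weak ridges near $\sigma_0$ and the ridges given by (ii). Call $v\notin\sigma_0$ \emph{allowed} if it lies in no marked ridge; this excludes $O(1)$ vertices. We choose distinct allowed vertices $v_1,v_2,\ldots$ and cells $\sigma_i\in C$ with $\sigma_i\sm\sigma_0=\{v_1,\ldots,v_i\}$. Any allowed $v_1$ will do, since $\sigma_0+v_1$ contains a second cell of $C$.

Given $\sigma_i$, the fan $\{\sigma_i-v_l:l\leq i\}$ is not poor and misses $A$. For $i=1$ this holds because its ridge lies in $\sigma_0$, and for $i>1$ because each of its ridges contains an allowed vertex. So there are $\sqrt n-O(1)$ choices of a new allowed $v_{i+1}$ completing it, and for each of them the cells $\sigma_i-v_l+v_{i+1}$ all lie in $Y^-$. A second cell of $C$ inside $\sigma_i+v_{i+1}$ must then contain $v_1,\ldots,v_{i+1}$, and we call it $\sigma_{i+1}$. Each $\sigma_i$ arises from at most $i!$ sequences, which proves \eqref{grow}.

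By (i), a connected set of cells each containing a weak ridge lies in at most two stars, and has diameter at most 3. If $C$ is such a set, apply \eqref{cone} with $v$ outside those weak ridges. This shows that every member of $\Z(C)$ is $d\omega$ for some $\omega$ supported on weak ridges.

Otherwise every cell of $C$ is within distance 4 of a cell satisfying \eqref{grow}, and so has at least $n^{2a+5}$ cells of $C$ within distance $r/2$. Let $D\subseteq C$ be maximal with pairwise distances greater than $r$, and let $T_D$ be the set of cells within distance $r$ of $D$. Then
\begin{equation}\label{fat}
|C|\geq n^{2r+a+3},\qquad C\subseteq T_D,\qquad |D|\leq n^{-2a-5}|C| .
\end{equation}
We show that a.s. no bond satisfying \eqref{fat} misses $Y^-$. The use of a small net is in the spirit of Sapozhenko \cite{Sap}, and the use of sprinkling and determinant bounds to handle all primes follows \cite{HKP,LuP}. Three simple facts are needed.

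First, suppose $Z(Y)$ is decreasing in $Y$ and changes by at most 1 when a cell is added. Then
\begin{equation}\label{tail}
\E\exp(\delta Z(Y_{p'+\delta}))\leq\exp(\delta\,\E Z(Y_{p'})).
\end{equation}
Indeed, for $c\in[0,1]$ we have $1+(1-p'-\delta)(e^{\delta c}-1)\leq e^{\delta(1-p')c}$, because $(1-\delta)(e^\delta-1)\leq\delta$. This is \eqref{tail} for one coordinate, and the coordinates can be integrated one at a time.

Second, write $z_\ell$ for $z$ over $\F_\ell$, and $z_0$ for $z$ over $\mathbb Q$. The space $\Z(T)$ is the kernel of an integer matrix whose minors are at most $n^{|T|}$ in absolute value, by Hadamard's inequality. A nonzero minor of maximum order is divisible by $\ell^{z_\ell(T)-z_0(T)}$, so
\begin{equation}\label{primes}
z_\ell(T)\leq z_0(T)+|T|\log n/\log\ell .
\end{equation}

Third,
\begin{equation}\label{count}
\text{if $z_\ell(T)\leq y$ for all $\ell$, then $T$ contains at most $2^{n(y+3)}$ bonds.}
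\end{equation}
For each such bond is the support of $\Z(T\sm I)$ over $\F_\ell$, for some $I$ and $\ell$ with $|I|<y$ and $z_\ell(T\sm I)=1$. Fix $I$. If $z_0(T\sm I)=0$, then $\ell$ divides a fixed nonzero minor, which leaves at most $N\log_2n$ primes. Otherwise $\Z(T\sm I)$ is spanned by the reduction of a fixed primitive integer vector with entries at most $n^N$, whose support changes for at most $N^2\log_2n$ primes. This gives \eqref{count}.

Now fix $A$, with no three members near a common cell. Let $m\geq n^{2r+a+3}$, $u=n^{-2a-5}m$, $y=n^{a+3}u$ and $\delta=n^{-a}/3$, and let $|D|\leq u$. Then $|T_D|\leq n^{2r}u$ and $|T_D\cap\st A|\leq2nu$. By \eqref{slope} and Lemma~\ref{ML}, each cell is free in $Y_{\kappa+\delta}$ with probability $O(\eps/\delta)$. So $\E\,z(T_D\sm Y_{\kappa+\delta})\leq u$ over every field, and \eqref{tail} gives
\[
\Pr\big(z(T_D\sm Y_{\kappa+2\delta})\geq y\big)\leq\exp(-n^3u/4).
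\]
There are at most $e^{nu}$ choices of $D$. So a.s. this event fails for all $m$ and $D$, over $\mathbb Q$ and over $\F_\ell$ for all $\ell\leq\exp(n^2u)$. Using \eqref{primes} for larger primes, we find that the set $T_D\sm(Y_{\kappa+2\delta}\sm\st A)$ has $z_\ell\leq3y$ for every $\ell$.

By \eqref{count} this set contains at most $e^{3ny}$ bonds. One of size $m$ has at least $m/2$ cells outside $\st A$, so it misses $Y^-$ with conditional probability at most $e^{-\delta m/2}$. Since $nu+3ny=o(\delta m)$, the sum over $m$, $D$ and these bonds is $o(1)$.

A space of vectors is spanned by its members of minimal support. So a.s., for every $\ell$ and every $Y\supseteq Y^-$, the space $\Z(\bar Y)$ consists of the $d\omega$ with $\omega$ supported on weak ridges and $d\omega=0$ on $Y$. By (i), $d$ is injective on cochains supported on weak ridges, and the equations split into systems with one or two unknowns. Their coefficients are $\pm1$, and at most one equation in each system involves two unknowns. Hence $z_\ell(\bar Y)$ does not depend on $\ell$, so $H_{k-2}(Y;\mathbb Z)$ is free. Its rank differs from the number of isolated ridges by at most the number of adjacent weak pairs. \qed

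\bigskip
It remains to prove Lemma~\ref{ML}. We first locate the transition roughly, for a whole class of nonconstant profiles. We then show that if $h(\kappa)$ were not tiny, a small random perturbation of the profile would make it exceed 1.

Both steps use a bound on $z(T)$ in terms of the number $e(T,\bar T)$ of Johnson edges leaving $T$. The idea of controlling the inclusions between two levels by such an edge boundary is used by Devlin and Kahn \cite{DK} to count disjoint pairs. The leading-term argument below is of the kind used in \cite{BK}.

\begin{lemma}\label{iso}
For all $k,b\geq2$ and $T\subseteq E$, we have $z(T)\leq\kappa|T|-e(T,\bar T)/n^2$.
\end{lemma}

\noindent\emph{Proof.}
Order the vertices at random and the $(k+1)$-sets lexicographically. The first nonzero entry in the column of $d$ indexed by $\sigma$ is at $\sigma+v$, where $v$ is the first vertex outside $\sigma$. So $|T|-z(T)$ is at least the number of distinct sets $\sigma+v$ obtained in this way from $\sigma\in T$. A $(k+1)$-set $\tau$ containing $m_\tau$ cells of $T$ is obtained with probability $m_\tau/(m_\tau+b-1)$. Since $(1-\kappa)|T|=\sum_\tau m_\tau/n$,
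\[
\kappa|T|-z(T)\geq\sum_\tau\Big(\frac{m_\tau}{m_\tau+b-1}-\frac{m_\tau}n\Big)\geq\sum_\tau\frac{m_\tau(k+1-m_\tau)}{n^2}=\frac{e(T,\bar T)}{n^2}.
\]
\qed

\medskip
Let $\Delta u(\sigma)$ be $u(\sigma)$ minus the average of $u$ over the neighbors of $\sigma$, and let $\En(u)=\av{u,\Delta u}$. Thus $\En(1_T)=e(T,\bar T)/(kbN)$ and $\av{|\Delta1_T|}=2\En(1_T)$. Put $\eta=10^{-4}$. The next lemma is stated for any $k$ with $|\kappa-1/2|\leq1/10$.

\begin{lemma}\label{sub}
Let $g=\Delta\phi$ with $\|\phi\|_\infty\leq\eta$, and let $\pp\geq\kappa+g$ take values in $[1/3,2/3]$. Let $\D$ be a subspace of $\Z$, and let $q=q(\pp)$ be defined with respect to $\D$. Then $\dim\D/N\geq\av{\pp-2g,q}$.
\end{lemma}

\noindent\emph{Proof.}
Here $h$ also refers to $\D$, so $h(0)=\dim\D/N$. Put $X=h(0)-\av{\pp,q}$, $\nu=\av{q(1-q)}$ and $T=\{q\geq1/2\}$. Then $\av{|q-1_T|}\leq2\nu$.

For $t\leq1/2$, the union of two independent samples from $t\pp$ is dominated by a sample from $\pp$. By Harris' inequality, a cell that is free for each sample need not be free for their union, so we use the dual form of this observation: if $\sigma$ is not free for the intersection of two independent samples from $\pp$, then it is not free for either sample. That intersection has profile $\pp^2\geq\pp/3$. Hence for $t\leq1/3$,
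\[
1-q(t\pp)\leq(1-q)^2,\qquad\text{that is,}\qquad q(t\pp)\geq q+q(1-q).
\]
Since $h(0)\geq\int_0^1\av{\pp,q(t\pp)}\,dt$, we get $X\geq\nu/9$.

Next let $\pp'=\pp1_{\bar T}$. By \eqref{slope}, $h(\pp')\geq\av{\pp1_T,q}$, and the right side is at least $\av{\pp,1_T}-2\nu$ and at least $\av{\pp,q}-2\nu$. For any $Y$, the members of $\D$ vanishing on $Y$ form a space of dimension at most $z(T)$ plus the number of free cells outside $T$. Also $|\av{g,1_T}|\leq2\eta\En(1_T)$. So Lemma~\ref{iso} gives
\[
\av{1_{\bar T},q(\pp')}\geq\av{\pp,1_T}-2\nu-z(T)/N\geq\En(1_T)/6-2\nu .
\]
Now $h(0)\geq h(\pp')+\av{\pp',q(\pp')}$ yields $X\geq\En(1_T)/18-3\nu$. Therefore $\En(1_T)\leq504X$, and
\[
|\av{g,q}|\leq2\eta\En(1_T)+4\eta\nu\leq X/2 .
\]
\qed

\medskip
From now on $\lambda=n^{-1/20}$. The rough location of the transition comes from comparing $\Z$ with the corresponding spaces on one vertex fewer. Comparison with nested smaller codes is also the method of \cite{RP}.

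\begin{lemma}\label{rough}
If $\|\phi\|_\infty\leq\eta$ and $n$ is large, then $h(\kappa+4\lambda+\Delta\phi)\leq e^{-1/\lambda}$.
\end{lemma}

\noindent\emph{Proof.}
Let $g=\Delta\phi$, and let the argument $x$ stand for the profile $1/2+x+g$. A \emph{minor of depth} $i$ consists of the cells having a prescribed intersection with some set $I$ of $i$ vertices. We regard it as a level of the simplex on $[n]\sm I$, with its own $\Z$ and the inherited profile. Choose $I$ uniformly, and take the minor containing a uniform cell. Let $h_i(x)$ and $\bar q_i(x)=-h_i'(x)$ be the expected values of its $h$ and $\bar q$.

Put $\delta=\lambda^6$. We claim that for $i\leq\lambda^{-16}$ and $x\in[2\lambda,4\lambda]$,
\begin{equation}\label{pair}
\lambda\bar q_i(x+\delta)\leq2\big(\bar q_i(x-\delta)-\bar q_i(x+\delta)\big)+\frac{100}{\lambda\delta^2}\big(h_{i+1}(x)-h_i(x)\big).
\end{equation}

Work in a fixed minor of depth $i$, and fix one of its vertices $v$. Let $E_0$ and $E_1$ be the minors formed by the cells avoiding and containing $v$. Denote their spaces by $\Z_0,\Z_1$, their probabilities of being free by $q^0,q^1$, and the parts of $Y$ in them by $Y_0,Y_1$. Restriction and extension by zero show that $q^0\geq q$ on $E_0$ and $q^1\leq q$ on $E_1$.

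By \eqref{cone} we may view $d$ as a map from $\F^{E_1}$ onto $\Z_0$, with kernel $\Z_1$, whose graph is $\Z$. Let $U=\Z_0(\bar Y_0)$, and let $W$ be the image under $d$ of the vectors vanishing on $Y_1$. These two spaces are independent, and
\[
z(\bar Y)=\dim\Z_1(\bar Y_1)+\dim U-\dim\big((U+W)/W\big).
\]
Let $\psi$ be the expectation of the last dimension at $x$. Its normalized average over $v$ and over minors is $h_{i+1}(x)-h_i(x)$.

Let $J=\lceil10/(\lambda\delta)\rceil$, let $\D$ be the sum of $J$ fresh independent copies of $U$, each sampled at $x$, and let $w=\E\dim\D$. Put $c=1/2-x-g$. We bound $w$ from both sides.

The expected dimension of a sum of copies of $U$ is concave in their number. So $\E\dim U-\E\dim(U\cap\D)\leq w/J$ at $x$. This difference is nonnegative at $x+\delta$. Hence, if $q'\leq q^0$ gives the probabilities of being free for $\D$, averaged over $\D$, then
\[
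\int_x^{x+\delta}\sum_{E_0}(q^0-q')\leq w/J .
\]
In $E_0$, both $\kappa$ and $\Delta\phi$ differ from their original values by $O((i+1)/n)=o(\lambda)$. So Lemma~\ref{sub} applies throughout $[x,x+\delta]$ and gives $w\geq\sum_{E_0}(c+\lambda)q'$ there. Averaging over this interval,
\begin{equation}\label{low}
(1+\lambda/10)\,w\geq\sum_{E_0}(c+\lambda)\,q(x+\delta).
\end{equation}

Now consider $d^{-1}(\D)\subseteq\F^{E_1}$, and let $q''\geq q^1$ give its averaged probabilities of being free. Its members vanishing on $Y_1$ form a space of dimension
\[
\dim\Z_1(\bar Y_1)+\dim\D-\dim\big((\D+W)/W\big).
\]
When $Y_1$ is sampled at a point of $[x-\delta,x]$, the last dimension has expectation between 0 and $J\psi$. Hence $\int_{x-\delta}^x\sum_{E_1}(q''-q^1)\leq J\psi$. Comparing with the profile 1 in \eqref{slope} also gives $w-J\psi\leq\sum_{E_1}(c+\delta)q''$ on this interval. Averaging,
\begin{equation}\label{up}
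w\leq\sum_{E_1}(c+\delta)\,q(x-\delta)+2J\psi/\delta .
\end{equation}

For uniform $v$, each cell lies in $E_0$ with probability $1/2+o(\lambda)$. So \eqref{low} and \eqref{up}, averaged over $v$ and over minors, give
\[
\E\av{c+0.8\lambda,\,q(x+\delta)}\leq\E\av{c+0.1\lambda,\,q(x-\delta)}+\frac{4J}\delta\big(h_{i+1}(x)-h_i(x)\big),
\]
which implies \eqref{pair}.

To finish, choose $x\in[0,6\lambda]$ and $0\leq i\leq\lceil\lambda^{-16}\rceil$ to maximize
\[
h_i(x)\exp\big(-\lambda^{-3}(3\lambda-x)^2-\lambda^{15}i\big).
\]
If the lemma fails, then $h_0(3\lambda)>e^{-1/\lambda}$, and so $|x-3\lambda|<\lambda$ and $i<\lambda^{-16}$. Write $H=h_i(x)$ and $s=2\lambda^{-3}(3\lambda-x)$. Maximality gives $\bar q_i(x)=sH$ and $h_{i+1}(x)-H\leq2\lambda^{15}H$. Since $h_i\leq\bar q_i$, we have $s\geq1$. For $|t|\leq2\delta$, convexity and maximality give
\[
H(1-st)\leq h_i(x+t)\leq H\big(1-st+O(\lambda^{-4}\delta^2)\big).
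\]
Using convexity again, $\bar q_i(x\pm\delta)=H(s+O(\lambda^2))$. So the left side of \eqref{pair} is at least $\lambda H/2$ and the right side is $O(\lambda^2H)$, a contradiction. \qed

\medskip
We need two more standard tools. First, $h$ is convex in the variables $-\log(1-p_\sigma)$ \cite{DRY}. Indeed, the $(\sigma,\tau)$ entry of its Hessian is $1/N$ times the probability that evaluation at $\sigma$ and at $\tau$ are proportional nonzero functionals on $\Z(\bar Y)$, and this matrix is positive semidefinite. Consequently, for $|\pp-1/2|\leq0.01$ and $|u|\leq0.01$,
\begin{equation}\label{convex}
h(\pp+u)\geq h(\pp)-\av{q(\pp),\,u+2u^2}.
\end{equation}

Second, the eigenvalues of $\Delta$ are $i(n+1-i)/(kb)\geq2i/n$ for $0\leq i\leq\min(k,b)$, and the eigenspaces up to the $i$th have total dimension $\binom ni$ (see \cite{MS}). Let $\Pi_\theta$ be the projection onto those with $i\leq\theta n$, and let $M_\theta$ be its rank. Its entries are at most its constant diagonal $M_\theta/N$. So a centered random vector $u$ with nonnegative covariances satisfies
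\begin{equation}\label{spec}
\E\av{(\Pi_\theta u)^2}\leq M_\theta\Var\av u,\qquad
\E\av{u^2}\leq\frac{\E\,\En(u)}{2\theta}+M_\theta\Var\av u .
\end{equation}

\medskip\noindent
\emph{Proof of Lemma~\ref{ML}.}
Let $G\in\mathbb R^E$ be a centered Gaussian vector with covariances $C_{\sigma\tau}=(1-\eta)^{\mathrm{dist}(\sigma,\tau)}$. This is a restriction of a positive definite product kernel on $\{0,1\}^n$. The average entry of $C$ is at most $e^{-\gamma n}$ for some fixed $\gamma>0$. Fix $\theta>0$ with $M_\theta\leq e^{\gamma n/10}$.

Fix a smooth function $\chi$ with $\chi(y)=y$ for $|y|\leq\eta$, $|\chi|\leq2\eta$, $0\leq\chi'\leq1$ and $\chi''$ bounded. Let $x$ be uniform on $[0,\eps]$ and independent of $G$. For $0\leq t\leq\sqrt\lambda$, set
\[
\pp=\kappa+x+\chi(\sqrt t\,G),\qquad H(t)=\E\,h(\pp),\qquad s=\min(\bar q,1-\bar q).
\]
Let $f$ be the indicator of the set of free cells in a sample $Y$ from $\pp$. We will show that, uniformly in $t$,
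\begin{align}
H(t)+\tfrac\eta4\,\E\,\En(q)&\leq5\lambda\,\E s+O(\eps),\label{one}\\
\E\,\En(f)&\geq\E s/150-O(\eps),\label{two}\\
2H'(t)&\geq\E\,\En(f)/5-5\eta\,\E s-O(\eps).\label{three}
\end{align}
Since $5\eta<1/750$, these give $H'\geq c_1\lambda^{-1}(H-c_2\eps)$ for fixed $c_1,c_2>0$. As $H(\sqrt\lambda)\leq1$, it follows that
\[
h(\kappa)\leq H(0)+\eps\leq(c_2+1)\eps+\exp(-c_1n^{1/40})=O(\eps).
\]

\emph{Proof of \eqref{one}.}
Write $G=\Pi_\theta G+\Delta\phi_0$, with $\Pi_\theta\phi_0=0$. The first term has exponentially small mean square, by \eqref{spec}. By symmetry, each coordinate of $\phi_0$ is a centered Gaussian of variance at most $(2\theta)^{-2}$. Let $\phi$ be $\sqrt t\,\phi_0$ truncated to $[-\eta/2,\eta/2]$. Since $t\leq n^{-1/40}$, Gaussian tail bounds give
\[
\pp=\kappa+\Delta\phi+\zeta,\qquad\text{with }\ \E\av{|\zeta|}=O(\eps).
\]
Let $u=4\lambda-\frac\eta2\Delta q$. Lemma~\ref{rough}, applied to $\phi-\frac\eta2q$, gives $h(\pp+u)\leq e^{-1/\lambda}+\av{|\zeta|}$. Using \eqref{convex} and $\av{(\Delta q)^2}\leq2\En(q)$, we obtain
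\[
h(\pp)+\tfrac\eta4\En(q)\leq5\lambda\bar q+e^{-1/\lambda}+\av{|\zeta|}.
\]
By duality the same holds with $1-\bar q$ in place of $\bar q$, at the cost of a further $\av{|\zeta|}$. This proves \eqref{one}.

\medskip
\emph{Proof of \eqref{two}.}
We first use the familiar principle that the derivative of a concentrated convex function is concentrated. We claim that, on average over $x$,
\begin{equation}\label{conc}
\Var_G\bar q=O(e^{-\gamma n/3}/\eps),\qquad \Var_Y\av f=O(N^{-1/3}/\eps),
\end{equation}
the second bound holding for each $G$. Note that $0\leq X'\leq X\leq3$ implies $\Var X\leq2\Var X'+6\,\E(X-X')$.

For the first bound, take $X=\bar q$ and $X'=(h(\pp)-h(\pp+\xi))/\xi$. The Gaussian Poincar\'e inequality gives $\Var X'\leq4e^{-\gamma n}/\xi^2$. Also $X-X'\leq\bar q(\pp)-\bar q(\pp+\xi)$, whose average over $x$ is at most $\xi/\eps$. Take $\xi=e^{-\gamma n/3}$.

For the second, take $X=\av{f1_{\bar Y}/(1-\pp)}$. Then $X$ and $\av f$ have the same mean. Moreover $\E X^2\geq\E\av f^2$, because conditioning on the absence of cells makes others more likely to be free. Form $Y'$ from $Y$ by adding each absent $\sigma$ with probability $\xi/(1-p_\sigma)$, and put
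\[
X'=\E\big[z(\bar Y)-z(\bar Y')\mid Y\big]/(\xi N).
\]
Then $0\leq X'\leq X$ and $\E X'\geq\bar q(\pp+\xi)$. The Efron--Stein inequality gives $\Var X'\leq1/(\xi^2N)$. Taking $\xi=N^{-1/3}$ proves \eqref{conc}.

Given $x$, the $q_\sigma$ are decreasing functions of $G$ with a common mean. They have nonnegative covariances, by Pitt's theorem that Gaussian variables with nonnegative covariances are associated \cite{Pitt}. So \eqref{spec}, \eqref{conc} and \eqref{one} give
\[
\E\big[\av{q^2}-\bar q^2\big]\leq O(\lambda)\,\E s+O(\eps).
\]
Since $\bar q(1-\bar q)\geq s/2$, it follows that $\E\av{q(1-q)}\geq\E s/3-O(\eps)$.

Given $\pp$, the $f_\sigma$ have nonnegative covariances, by Harris' inequality. Apply \eqref{spec} to $f-q$, with $1/100$ in place of $\theta$. Since $M_{1/100}\leq N^{1/10}$, \eqref{conc} gives
\[
\E\,\En(f)\geq\E\,\En(f-q)\geq\tfrac1{50}\,\E\av{q(1-q)}-O(\eps),
\]
and \eqref{two} follows.

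\medskip
\emph{Proof of \eqref{three}.}
Let $Q_{\sigma\tau}=-\partial q_\sigma/\partial p_\tau\geq0$, and let $R=\{\sigma:|\sqrt t\,G_\sigma|>\eta\}$, so that $\E\av{1_R}=O(\eps)$. Gaussian integration by parts gives
\[
2H'(t)\geq\E\,\Gamma-O(\eps),\qquad\text{where }\ \Gamma=\frac1N\sum_{\sigma,\tau\notin R}C_{\sigma\tau}Q_{\sigma\tau}.
\]
Fix $\pp$. Let $V$ be the set of cells avoiding a random set of $i=\lceil\eta n\rceil$ vertices, and let $z_V$ denote $z$ for the simplex on the other vertices. Let $F$ be the set of free cells. Say that $\tau$ is a \emph{partner} of $\sigma\in F$ if adding $\tau$ to $Y$ makes $\sigma$ nonfree. For given $\sigma$ and $\tau$ this has probability at most $Q_{\sigma\tau}$.

Let $L$ be the set of cells of $(Y\cap F\cap V)\sm R$ with no partner in $V\sm R$. For $\sigma\in L$, choose $\alpha_\sigma\in\Z$ equal to 1 at $\sigma$ and 0 on the rest of $Y$. Suppose $\alpha_\sigma(\tau)\neq0$ for some other $\tau\in V\sm R$. As $\tau$ is not a partner of $\sigma$, there is a second choice of $\alpha_\sigma$ that vanishes at $\tau$, and the difference of the two choices shows that $\tau\in F$. So the restrictions of the $\alpha_\sigma$ to $V$ are supported in $F\cup R$. They are independent, and therefore
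\[
|L|\leq z_V(F\cap V)+|R\cap V| .
\]
Consequently the number of pairs $(\sigma,\tau)$ in $V\sm R$ with $\tau$ a partner of $\sigma$ is at least
\[
|Y\cap F\cap V|-z_V(F\cap V)-2|R\cap V| .
\]

Apply Lemma~\ref{iso} to $z_V$, take expectations over $Y$ and $V$, and divide by $|V|$. Given $\sigma\in V$, the probability that $\tau\in V$ is at most $C_{\sigma\tau}$, and it equals $1-i/b$ if $\tau$ is adjacent to $\sigma$. Also, whether $\sigma$ is free is independent of whether $\sigma\in Y$. We get
\begin{align*}
\Gamma&\geq\Big\langle\pp-\frac k{n-i},\,q\Big\rangle+\frac{k(b-i)}{(n-i)^2}\,\E_Y\En(f)-2\av{1_R}\\
&\geq\tfrac15\,\E_Y\En(f)-5\eta\bar q-2\av{1_R}.
\end{align*}
Duality preserves $Q$ and $\En(f)$, so the last bound also holds with $1-\bar q$ in place of $\bar q$. This proves \eqref{three}, and with it the lemma. \qed

\end{document}
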